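# An Eckart–Young theorem for tensor networks, independent of the order

Claude

*Autonomous unpublished manuscript*

## Abstract

Truncating a tensor of order $d$ to Tucker, tensor-train or hierarchical format by successive SVDs can lose a factor of order $d$ in squared error. We show that one extra diagonal scaling per SVD removes the dependence on $d$. For every tree network, the modified sweep with output rank $R$ has squared error at most $(R+1)/(R+1-r)$ times that of the best approximation of rank $r$. Thus rank $r$ gives the factor $r+1$, and rank $\lceil(1+1/\varepsilon)r\rceil$ gives $1+\varepsilon$.

At high accuracy the factor improves to $R/(R+1-r)$. Assuming the Unique Games Conjecture, it is NP-hard to beat this constant, for every $2\le r\le R$. We also show that, for every fixed tree and unbounded prescribed ranks, beating the classical factor is NP-hard under the Small-Set Expansion Hypothesis.

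## 1. Introduction

Kilmer, Horesh, Avron and Newman [1] start from the observation that the Tucker and tensor-train formats have no Eckart–Young theorem. They obtain one in the $\star_M$ algebra, where the rank constraint separates into independent matrix problems. This paper treats the case of many interacting rank constraints, and asks how close to Eckart–Young an efficient algorithm can come.

### Setting

Let $T\in\mathbb F^{n_1}\otimes\cdots\otimes\mathbb F^{n_d}$, where $\mathbb F$ is $\mathbb R$ or $\mathbb C$. Tensors carry the Frobenius norm. For $A\subset[d]$, the *$A$-unfolding* is the matrix whose rows are indexed by the modes in $A$. Its rank is $\operatorname{rank}_A T$.

A *tree format* is a tree with $m$ edges in which each mode is attached to a node. Nodes without a mode have degree at least three. Root the tree, number the edges so that descendants come first, and let $A_j$ be the set of modes below edge $j$. Then

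$$i<j\quad\Longrightarrow\quad A_i\subset A_j\ \text{ or }\ A_i\cap A_j=\emptyset. \tag{1}$$

For $r=(r_1,\dots,r_m)$ put

$$\mathcal M_r=\{X:\operatorname{rank}_{A_j}X\le r_j\text{ for all }j\},\qquad \mathrm{OPT}_r(T)=\min_{X\in\mathcal M_r}\|T-X\|^2 .$$

The Tucker format is a star, with $m=d\geq3$. The tensor-train (TT) format is a path, with $m=d-1$. The hierarchical Tucker format has $m=2d-3$. All approximation factors refer to **squared** error.

### Previous results

**The classical factor.** HOSVD [2], sequentially truncated HOSVD [3], TT-SVD [4] and hierarchical SVD [5] achieve the factor $m$. Their $\star_M$ analogues for the Tucker format have the same bound [6].

Fahrbach and Ghadiri [7] proved that the factor $d$ is tight for HOSVD, ST-HOSVD and HOOI. They asked for either a better polynomial-time algorithm or a hardness proof under standard assumptions. The question for general trees is Problem 6.1 of the 2026 Simons workshop list [8], which reports no known general improvement for any tree format.

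**Larger output rank.** Mahankali, Woodruff and Zhang [9] obtain the factor $1+\varepsilon$ for tensor trains with output rank $O((dr/\varepsilon)\log d)$, and extend their method to trees. Their algorithms with output rank exactly $r$ take exponential time in the parameters.

**Hardness.** Exact best approximation is NP-hard [10], and there are running-time lower bounds for factors near one [9].

**Additive guarantees.** Recent work on learning quantum states [11] gives a compression sweep that preserves overlaps with all states of bounded rank, with an error independent of $d$. It is the closest work in spirit, and we claim no priority for order-free additive estimates. Such estimates do not give an approximation factor when $\mathrm{OPT}_r\ll\|T\|^2$, which is the regime of interest in compression.

### New results

Section 2 defines the *shrinking sweep*, which has a parameter $\theta\in[0,1]$. It uses $m$ SVDs of the same sizes as the classical sequential algorithm, which is the case $\theta=0$.

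**Theorem 1.** Take any tree format, any $T\ne0$, and ranks $1\le r_j\le R_j$. Put

$$c=\max_j\frac{R_j+1}{R_j+1-r_j}.$$

The shrinking sweep returns $Y\in\mathcal M_R$ with the following properties.

**(a)** If $\theta=1$, then for every $X\in\mathcal M_r$,

$$\|T-Y\|^2\le c\,\|T-X\|^2\qquad\text{and}\qquad \|Y-X\|^2\le c\,\|T-X\|^2 .$$

**(b)** If $\theta=1$, an explicit scalar multiple $\widehat Y$ of $Y$ satisfies

$$\|T-\widehat Y\|^2\le \max_j\frac{R_j+\ell}{R_j+1-r_j}\cdot\mathrm{OPT}_r(T),\qquad \ell=\min\Big\{1,\ \frac{c\,\mathrm{OPT}_r(T)}{\|T\|^2}\Big\}.$$

**(c)** If $\max_j r_j/R_j\le\beta\le1$ and $\theta=1-\beta$, then

$$\|T-Y\|^2\le(1+\beta+\cdots+\beta^{m-1})\,\mathrm{OPT}_r(T).$$

The sweep with $\theta=1$ does not use $r$, so (a) and (b) hold for all $r\le R$ at once. Part (c) contains the Eckart–Young theorem ($m=1$) and the classical bound ($\beta=1$). For equal ranks on all edges, the comparison is as follows.

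| Output rank | Previously | Theorem 1 |
|---|---|---|
| $r$ | factor $m$ | factor $\min(m,r+1)$ |
| $2r-1$ | factor growing linearly in $m$ | factor $2$ |
| enough for factor $1+\varepsilon$ | rank $O((dr/\varepsilon)\log d)$ | rank $\lceil(1+1/\varepsilon)r\rceil$ |

As the relative error tends to zero, the factor in (b) tends to $R/(R+1-r)$. The next theorem shows that this constant is optimal.

**Theorem 2.** Fix integers $2\le r\le R$ and $\varepsilon\in(0,1)$, and assume the Unique Games Conjecture (UGC). Consider the Tucker format, with the order part of the input. Given a $0/1$ tensor $T$ as a list of its nonzero entries, and a number $\Delta$ with $\mathrm{OPT}_r(T)\le\Delta\le\varepsilon\|T\|^2$, it is NP-hard to distinguish

$$\mathrm{OPT}_r(T)\le\Big(\frac{R+1-r}{R}+\varepsilon\Big)\Delta\qquad\text{from}\qquad \mathrm{OPT}_R(T)\ge(1-\varepsilon)\Delta .$$

A proof of UGC has been announced [12]. We do not rely on it. If it is correct, Theorem 2 is an unconditional NP-hardness result.

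The last theorem treats the opposite regime, where the tree is fixed, $R=r$, and the rank is unbounded.

**Theorem 3.** Fix any tree format with $m\ge2$ edges and any $\varepsilon\in(0,1)$. Under the Small-Set Expansion Hypothesis (SSEH), it is NP-hard to approximate $\mathrm{OPT}_r(T)$ within the factor $m-\varepsilon$. This holds for $0/1$ tensors given as full arrays, with all $r_j$ equal.

Together, Theorems 1 and 3 answer the question of [7, 8]. The factor $m$ can be beaten whenever all $r_j<m-1$, or whenever all ranks may be increased. Under SSEH and $\mathrm P\ne\mathrm{NP}$, no smaller constant works for all prescribed ranks.

The shrinkage rule is borrowed from the Frequent Directions algorithm for streaming matrices [13], whose error does not grow with the length of the stream. Here the edges of the tree play the role of the stream. A different soft thresholding of hierarchical tensors, with order-dependent error bounds, was studied in [14].

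## 2. The shrinking sweep

Set $T_0=T$. For $j=1,\dots,m$, do the following.

1. Let $s_1\ge s_2\ge\cdots$ be the **squared** singular values of the $A_j$-unfolding of $T_{j-1}$, padded with zeros. Let $u_i$ be the left singular vectors, and put $\lambda_j=s_{R_j+1}$.
2. Define an operator on the modes in $A_j$ by
$$S_j=\sum_{i\le R_j,\ s_i>0}\sqrt{1-\theta\lambda_j/s_i}\ \,u_iu_i^* .$$
3. Set $T_j=S_jT_{j-1}$.

With $S=S_m\cdots S_1$ and $\nu=\prod_j\|S_j\|_{\rm op}^2$, the outputs are

$$Y=S^*ST,\qquad \widehat Y=Y/\nu .$$

If $\nu=0$, then $S=0$ and we put $\widehat Y=0$.

**Cost.** As in the classical algorithm, one stores $T_j$ in the coordinates $u_1,\dots,u_{R_j}$. Suppose the truncated SVD at step $j$ is $U\Sigma V^*$, and let $\Gamma=\operatorname{diag}\sqrt{1-\theta\lambda_j/s_i}$. The classical algorithm stores $U$ as a node tensor and continues with $\Sigma V^*$. The shrinking sweep stores $U\Gamma$ and continues with $\Gamma\Sigma V^*$. The resulting network is $Y$. As in the classical bounds, SVDs are treated as exact.

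The Tucker sweep also takes polynomial time in the sparse model of Theorem 2. If $T$ is a sum of $N$ elementary tensors, so are all $T_j$ and $Y$. For a tensor $\sum_h\bigotimes_i t_{h,i}$, the Gram matrix of the mode-$j$ unfolding is

$$\sum_{h,h'}t_{h,j}t_{h',j}^*\prod_{i\ne j}t_{h',i}^*t_{h,i}.$$

## 3. Proof of Theorem 1

### Preliminaries

Fix $X\in\mathcal M_r$. Define

$$X_0=X,\qquad X_j=S_jX_{j-1},\qquad E_j=T_j-X_j,\qquad C_j=(I-S_j^2)^{1/2}.$$

An operator acting only on modes inside $A$, or only on modes outside $A$, multiplies the $A$-unfolding on one side. It therefore cannot increase $\operatorname{rank}_A$. By (1), each of $S_1,\dots,S_j$ has this property for $A=A_j$. This has two consequences.

First, $Y=S_1\cdots S_jZ$ for some tensor $Z$, and $\operatorname{rank}_{A_j}(S_jZ)\le R_j$. Hence $Y\in\mathcal M_R$.

Second,

$$\operatorname{rank}_{A_j}(GX_{j-1})\le r_j\quad\text{for every operator $G$ on the modes in }A_j. \tag{2}$$

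If $B$ is a contraction, then $0\preceq I-B^*B\preceq I$, so $(I-B^*B)^2\preceq I-B^*B$. Therefore

$$\|T-B^*BT\|^2\le\|T\|^2-\|BT\|^2. \tag{3}$$

Since $\|Z\|^2=\|S_jZ\|^2+\|C_jZ\|^2$ for every $Z$, telescoping and (3) give

$$\|T-Y\|^2\le L:=\|T\|^2-\|T_m\|^2=\sum_j\|C_jT_{j-1}\|^2, \tag{4}$$

$$\|T-X\|^2=\|E_m\|^2+\sum_j\|C_jE_{j-1}\|^2. \tag{5}$$

The classical proof compares every term of (4) with the whole of $\|T-X\|^2$, which costs the factor $m$. We compare each term of (4) with the corresponding term of (5).

### Part (a)

Let $\theta=1$. At step $j$ put $t_j=\sum_{i>R_j+1}s_i$. The $A_j$-unfolding of $C_jT_{j-1}$ has squared singular values $\min(s_i,\lambda_j)$. In particular, its first $R_j+1$ singular values are equal. Thus

$$\|C_jT_{j-1}\|^2=(R_j+1)\lambda_j+t_j. \tag{6}$$

By (2) and the matrix Eckart–Young theorem,

$$\|C_jE_{j-1}\|^2=\|C_jT_{j-1}-C_jX_{j-1}\|^2\ge(R_j+1-r_j)\lambda_j+t_j. \tag{7}$$

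Hence $\|C_jT_{j-1}\|^2\le c\|C_jE_{j-1}\|^2$. Summing and using (4) and (5),

$$\|T-Y\|^2\le L\le c\,\|T-X\|^2. \tag{8}$$

For the second inequality, consider the linear map

$$WZ=(SZ,\ C_1Z,\ C_2S_1Z,\ \dots,\ C_mS_{m-1}\cdots S_1Z).$$

It is an isometry, by the same telescoping. We have $Y=W^*(ST,0,\dots,0)$ and $X=W^*WX$. Therefore

$$\|Y-X\|^2\le\|E_m\|^2+\sum_j\|C_jX_{j-1}\|^2. \tag{9}$$

Write $x=\|C_jX_{j-1}\|$, $y=\|C_jT_{j-1}\|$ and $\alpha=r_j/(R_j+1)$. The unfolding of $C_jT_{j-1}$ has operator norm $\sqrt{\lambda_j}$, and that of $C_jX_{j-1}$ has nuclear norm at most $\sqrt{r_j}\,x$. By (6), their inner product has modulus at most $\sqrt\alpha\,xy$. So

$$\|C_jE_{j-1}\|^2\ge x^2-2\sqrt\alpha\,xy+y^2\ge(1-\alpha)x^2\ge x^2/c .$$

Inserting this in (9) and using (5) gives $\|Y-X\|^2\le c\|T-X\|^2$.

### Part (b)

Take $X$ optimal and put $\ell_0=L/\|T\|^2$. By (8), $\ell_0\le\ell$. We claim that

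$$\|T-\widehat Y\|^2\le L-(1-\ell_0)\sum_j\lambda_j. \tag{10}$$

If $\nu=0$, then $\ell_0=1$ and both sides equal $\|T\|^2$. Otherwise, at every step,

$$\|S_j\|_{\rm op}^2=1-\lambda_j/s_1\le1-\lambda_j/\|T\|^2 .$$

It follows that $1/\nu\ge1+\sum_j\lambda_j/\|T\|^2$. Apply (3) to the contraction $S/\sqrt\nu$ and use $\|ST\|^2=(1-\ell_0)\|T\|^2$. This gives (10).

By (6), the right side of (10) equals $\sum_j[(R_j+\ell_0)\lambda_j+t_j]$. By (5) and (7),

$$\mathrm{OPT}_r(T)\ge\sum_j[(R_j+1-r_j)\lambda_j+t_j].$$

The factor in (b) is at least one, so comparing the two sums term by term proves (b).

### Part (c)

Let $\theta=1-\beta$. Put $a_0=0$ and $a_{k+1}=a_k+\beta^k$, so that $\beta^k+\theta a_k=1$. We show that, for $k=m-j$,

$$\|C_jT_{j-1}\|^2\le a_{k+1}\|E_{j-1}\|^2-a_k\|E_j\|^2. \tag{11}$$

The right side equals $\|GE_{j-1}\|^2$, where $G=(\beta^kI+a_kC_j^2)^{1/2}$. If $\lambda_j=0$, the left side vanishes. So assume $\lambda_j>0$.

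The squared singular values of the unfolding of $GT_{j-1}$ are, in some order,

$$w_i=\beta^ks_i+a_k\theta\lambda_j\ge\lambda_j\quad(i\le R_j),\qquad w_i=a_{k+1}s_i\ge s_i\quad(i>R_j).$$

By (2) and Eckart–Young, $\|GE_{j-1}\|^2$ is at least the sum of all but the $r_j$ largest $w_i$. Hence

$$\|GE_{j-1}\|^2\ge\sum_i\min(w_i,\lambda_j)-r_j\lambda_j\ge(R_j-r_j)\lambda_j+\sum_{i>R_j}s_i .$$

On the other hand, $\|C_jT_{j-1}\|^2=\theta R_j\lambda_j+\sum_{i>R_j}s_i$, and $\theta R_j\le R_j-r_j$. This proves (11). Summing over $j$ gives $L\le a_m\|T-X\|^2$, and (4) finishes the proof. ∎

## 4. Consequences, and the need for shrinkage

**Corollary 4 ($\star_M$ networks).** Let $T\in\mathbb C^{n_1\times\cdots\times n_d\times n}$, and let $M$ be a nonzero multiple of a unitary matrix. Fix a tree format on the first $d$ modes, and prescribe ranks $r^{(k)}\le R^{(k)}$ for the $k$-th slice of $T\times_{d+1}M$ along the last mode. Sweeping each slice and transforming back gives the bounds of Theorem 1(a) and (c), with maxima also taken over $k$.

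*Proof.* The constraints separate over the transformed slices, and the squared norm is a fixed multiple of the sum of their squared norms. ∎

The case $d=2$, $R=r$ of (c) is the Eckart–Young theorem of [1].

The second inequality in Theorem 1(a) lets the sweep be used inside an iterative solver.

**Corollary 5 (truncated iterations).** Let $\Phi$ be a $\rho$-Lipschitz map on tensors with fixed point $U$, and suppose $q=\rho\sqrt c<1$. Let $Z_{k+1}$ be the output $Y$ of the sweep with $\theta=1$ applied to $\Phi(Z_k)$. If $X$ is a best approximation to $U$ in $\mathcal M_r$, then

$$\|Z_k-U\|\le q^k\|Z_0-X\|+\frac{1+\sqrt c}{1-q}\,\|U-X\| .$$

*Proof.* By Theorem 1(a) and the triangle inequality,

$$\|Z_{k+1}-X\|\le\sqrt c\,\|\Phi(Z_k)-X\|\le q\|Z_k-X\|+(q+\sqrt c)\|U-X\|.$$

Iterate this inequality and add $\|U-X\|$. ∎

For example, Richardson iteration for a positive definite system with condition number $\kappa$ has $\rho=(\kappa-1)/(\kappa+1)$. Taking $R\ge(\kappa+1)r$ gives $c\le2$ and $q\le\sqrt\rho$. The iterates then come within $3(\kappa+1)\|U-X\|$ of the solution, up to a geometrically decaying term. Neither this constant nor the rank depends on $d$.

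**The classical algorithms have no order-free guarantee.** The following example adapts one in [7]. For $R\ge2$ and $d\ge3$, let

$$T=\sum_{j=1}^d e_0^{\otimes(j-1)}\otimes e_1\otimes e_0^{\otimes(d-j)}+\sqrt2\sum_{a=2}^Re_a^{\otimes d}.$$

The first sum has rank two across every cut, so $\mathrm{OPT}_2(T)\le2(R-1)$.

Run TT-SVD or ST-HOSVD with rank $R$. At step $j\le d-2$, the squared singular values are $d-j$, $1$, and $R-1$ copies of $2$. The algorithm therefore deletes the $j$-th term of the first sum. Its final squared error is at least $d-2$. HOSVD deletes all $d$ terms. All three algorithms thus need $R=\Omega(d)$ to come within a constant factor of $\mathrm{OPT}_2$.

## 5. Proof of Theorem 2

### Tools

A *unique game* is a bipartite graph on $V\cup W$ with a permutation $\pi_{vw}$ of $[k]$ on each edge. A labeling $\Lambda$ satisfies the edge if $\pi_{vw}(\Lambda(w))=\Lambda(v)$.

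UGC [15] states that for every $\eta>0$ there is a $k$ for which it is NP-hard to distinguish games in which a $1-\eta$ fraction of the edges can be satisfied from games in which at most an $\eta$ fraction can. The graph may be assumed regular on the side $V$ [16].

For $f:\Omega^k\to[0,1]$ with the uniform measure, the low-degree influence $I_i^{\le D}(f)$ is the total squared Fourier weight on terms of degree at most $D$ that involve coordinate $i$. It is convex in $f$, is at most one, and satisfies $\sum_iI_i^{\le D}(f)\le D$.

**Fact (Dinur, Mossel and Regev [17, Theorem 3.1]).** Let $K$ be a symmetric Markov operator on a finite set $\Omega$, with all eigenvalues but one of modulus less than one. For every $\gamma>0$ there are $\kappa,\tau>0$ and $D$ with the following property. For all $k$ and all $f,g:\Omega^k\to[0,1]$,

$$\mathbb Ef,\ \mathbb Eg\ge\gamma\ \text{ and }\ \max_iI_i^{\le D}(f)<\tau\quad\Longrightarrow\quad\mathbb E[f\cdot K^{\otimes k}g]\ge\kappa .$$

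The cited theorem bounds this expectation below by a Gaussian probability, up to an arbitrarily small error. That probability is positive and increasing in both means, which gives the form above.

### A constraint problem

Consider variables $z_i\in\mathbb Z_q$. A *term* is an expression $z_i+a$ with $a\in\mathbb Z_q$, and a *constraint* is a list of terms. The next lemma is a variant of the tests of Bansal and Khot [18] and Svensson [19], with the standard decoding from [20].

**Lemma 6.** Assume UGC, and fix $q\ge2$ and $\varepsilon\in(0,1)$. Given a list of constraints, it is NP-hard to distinguish the following cases.

- **Yes:** under some assignment, in at least a $1-\varepsilon$ fraction of the constraints all terms are equal.
- **No:** under every assignment, in at least a $1-\varepsilon$ fraction of the constraints the terms take all $q$ values.

*Proof.* Let $b=\lceil2/\varepsilon\rceil$ and $\Omega=\mathbb Z_q\times\{0,\dots,b-1\}$. Call the two components the *value* and the *flag*.

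Let $K$ be the average of two Markov operators. The first resamples the flag. The second resamples the value if the flag is $0$, and otherwise does nothing. Both are orthogonal projections and $K$ is irreducible, so the Fact applies.

Put $\gamma=\varepsilon/(3q)$ and obtain $\kappa,\tau,D$. Choose $t$ with $(1-\kappa)^t\le\gamma$. Then choose $\eta$ with $t\eta\le\varepsilon/2$ and $4D\eta/\tau^2\le\gamma$.

Given a unique game, introduce for each $w\in W$ a table $F_w:\Omega^k\to\mathbb Z_q$ satisfying $F_w(x+a)=F_w(x)+a$. Here $x+a$ adds $a$ to all $k$ values. We use one variable for each orbit of this action, so each entry $F_w(x)$ is a term.

Generate a constraint as follows. Choose $v\in V$ and $x\in\Omega^k$ uniformly. Independently for $i=1,\dots,t$, choose a neighbor $w_i$ of $v$ and a point $x^i\sim K^{\otimes k}(x,\cdot)$. The terms are

$$F_{w_i}(x^i\circ\pi_{vw_i}),\qquad\text{where }(x\circ\pi)_j=x_{\pi(j)}.$$

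This distribution is uniform on a list of polynomial length, with repetitions.

*Completeness.* Given a labeling $\Lambda$ satisfying a $1-\eta$ fraction of the edges, let $F_w(x)$ be the value of $x_{\Lambda(w)}$. All terms agree if the $t$ edges are satisfied and the flag of $x_{\Lambda(v)}$ is nonzero. This fails with probability at most $t\eta+1/b\le\varepsilon$.

*Soundness.* Suppose no labeling satisfies more than an $\eta$ fraction of the edges. Fix an assignment and $a\in\mathbb Z_q$. Put

$$f_w=\mathbf 1[F_w=a],\qquad f_v(x)=\mathbb E_{w\sim v}\,f_w(x\circ\pi_{vw}).$$

These functions have mean $1/q$. Given $v$ and $x$, the constraint misses the value $a$ with probability $(1-K^{\otimes k}f_v(x))^t$.

Call $v$ *influential* if $I_i^{\le D}(f_v)\ge\tau$ for some $i$. Suppose $v$ is not influential, and let $g=\mathbf 1[K^{\otimes k}f_v<\kappa]$. By symmetry of $K$, we have $\mathbb E[f_v\cdot K^{\otimes k}g]<\kappa$, so the Fact gives $\mathbb Eg<\gamma$. Given such a $v$, the value $a$ is therefore missed with probability at most $2\gamma$.

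Let $p$ be the fraction of influential vertices. Label each of them by a coordinate $i$ of influence at least $\tau$. By convexity, at least a $\tau/2$ fraction of its neighbors $w$ satisfy $I^{\le D}_{\pi_{vw}^{-1}(i)}(f_w)\ge\tau/2$. Each $w$ has at most $2D/\tau$ coordinates of influence at least $\tau/2$. Label it by a random one, if there is any.

This labeling satisfies at least a $p\tau^2/(4D)$ fraction of the edges in expectation, so $p\le\gamma$. Hence $a$ is missed with probability at most $3\gamma$. A union bound over $a$ gives $3q\gamma=\varepsilon$. ∎

We may also assume that no constraint contains the same variable with two different constants, because such a constraint never has all its terms equal. Indeed, apply Lemma 6 with $\varepsilon/2$. If more than an $\varepsilon/2$ fraction of the constraints are of this kind, the instance is recognizably a No instance. Otherwise delete them, and both cases hold with $\varepsilon$.

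### The tensor

Take $q=R$, and let $n$ be the number of variables. For each constraint $C$ and each $u\in\mathbb Z_q$, form a word $x^{C,u}\in(\mathbb Z_q\cup\{*\})^n$. Its $i$-th letter is $u-a$ if $C$ contains the term $z_i+a$, and is $*$ otherwise.

Let $\Delta$ be the number of these words, counted with repetition. Add $\lceil\Delta/\varepsilon\rceil$ copies of the all-$*$ word. List all the words as $x^0,\dots,x^{N-1}$ and set

$$T=\sum_{h=0}^{N-1}e_{x^h_1}\otimes\cdots\otimes e_{x^h_n}\otimes e_{\mathrm{bin}(h)}.$$

The first $n$ modes have dimension $R+1$. The factor $e_{\mathrm{bin}(h)}$ spells $h$ in binary across $\lceil\log_2N\rceil$ further modes of dimension two. Since $r\ge2$, the rank constraints on these modes are vacuous. Keeping only the added words shows that $\mathrm{OPT}_r(T)\le\Delta\le\varepsilon\|T\|^2$.

**Yes case.** Let $z$ be a good assignment. In mode $i$, project onto the $r$ symbols

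$$*,\ z_i,\ z_i+1,\ \dots,\ z_i+r-2 .$$

Suppose all terms of $C$ equal $u_0$. Then the letters of $x^{C,u}$ other than $*$ are $z_i+(u-u_0)$. So $r-1$ of the $R$ words of $C$ survive. The squared error is at most $\big((R+1-r)/R+\varepsilon\big)\Delta$.

**No case.** Let $X\in\mathcal M_R$. For each $i\le n$, choose a unit vector $\xi_i\in\mathbb F^{R+1}$ orthogonal to the column space of the mode-$i$ unfolding of $X$. The orthogonal projection $P=\bigotimes_{i\le n}(I-\xi_i\xi_i^*)$ fixes $X$. Since the vectors $e_{\mathrm{bin}(h)}$ are orthonormal,

$$\|T-X\|^2\ge\|T\|^2-\|PT\|^2=\sum_h\Big(1-\prod_{i\le n}\big(1-|\xi_i(x_i^h)|^2\big)\Big).$$

Draw a random word $z$ with independent letters of laws $|\xi_i(\cdot)|^2$. The last sum is the expected number of listed words that agree with $z$ in some position.

If $z$ contains a $*$, it agrees with all the added words, and there are at least $\Delta$ of them. Otherwise $z$ is an assignment, and it agrees with $x^{C,u}$ exactly when some term of $C$ takes the value $u$. This happens for at least $(1-\varepsilon)\Delta$ words. Hence $\|T-X\|^2\ge(1-\varepsilon)\Delta$. ∎

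## 6. Proof of Theorem 3

Let $K$ be the random-walk matrix of a $D$-regular graph on $V$. Inner products and norms of *functions* in this section use the uniform probability measure. The expansion of $S\subset V$ is the probability that a step from a random vertex of $S$ leaves $S$.

SSEH [21] states that for every $\eta\in(0,1)$ there is a $\delta>0$ for which the following cases are NP-hard to distinguish.

- **Yes:** some set of size $\delta|V|$ has expansion at most $\eta$.
- **No:** every set of size $\delta|V|$ has expansion at least $1-\eta$.

We may assume that $\delta|V|$ is an integer and is at least two.

We construct a tensor for which each edge of the tree forces the loss of a $\delta$ fraction of the squared norm. In the Yes case the $m$ losses can nearly coincide. In the No case they are nearly orthogonal.

**Lemma 7.** In the No case, every $g:V\to[0,1]$ with mean $\delta$ satisfies $\|Kg\|^2\le9\eta^{1/3}\delta$.

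*Proof.* By convexity we may take $g=\mathbf 1_S$ with $|S|=\delta|V|$. Put $\xi=\eta^{1/3}$ and $U=S\cup\{Kg>\xi\}$. Then $|U|=M|S|$ with $1\le M\le2/\xi$.

A random subset of $U$ of size $|S|$ contains any given pair of vertices of $U$ with probability at least $1/(2M^2)$. The No condition therefore gives $\langle\mathbf 1_U,K\mathbf 1_U\rangle\le2M^2\eta\delta\le8\xi\delta$. Finally, $\|Kg\|^2\le\xi\delta+\langle\mathbf 1_U,Kg\rangle\le9\xi\delta$. ∎

### Local states

By König's theorem, $K$ is the average of the matrices of $D$ permutations $\sigma_1,\dots,\sigma_D$. Choose a prime $p>9\max(m,D^m)/\eta$ of polynomial size, and an injection $a\mapsto\bar a$ from $[D]^m$ to $\mathbb F_p^\times$. Put

$$B=V\times\mathbb F_p^2,\qquad\Sigma=[D]^m\times\mathbb F_p^\times .$$

A *state* of a tree node is $\omega=(v,w,a,s)\in B\times\Sigma$. We call $(a,s)$ its *seed*. On an incident edge $j$, the state shows the value

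$$b_j(\omega)=\big(\sigma_{a_j}(v),\ w+j\cdot(s,\bar as^2)\big)\in B .$$

For distinct edges $i,j$, the following properties hold.

**(P1)** For each seed, $b_j$ is a bijection of $B$. This is immediate.

**(P2)** The values $b_i(\omega)$ and $b_j(\omega)$ determine $\omega$.

Their second components differ by $(i-j)(s,\bar as^2)$. This determines the seed, and (P1) determines the rest.

**(P3)** If $x\ne x'$, at most $2D^{2m}$ pairs of states satisfy $b_i(\omega)=x$, $b_i(\omega')=x'$ and $b_j(\omega)=b_j(\omega')$.

These conditions determine $(\alpha,\alpha')=(s-s',\ \bar as^2-\bar a's'^2)$. If this vector were zero, the seeds would agree and (P1) would force $\omega=\omega'$, which is impossible. Otherwise, for each $a,a'$, the equation $\bar as^2-\bar a'(s-\alpha)^2=\alpha'$ is a nontrivial polynomial equation in $s$ of degree at most two. The seeds and $x,x'$ then determine both states.

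**(P4)** Consider the Markov operator from $b_i(\omega)$ to $b_j(\omega)$ for uniform $\omega$. It acts as $K^2$ on functions of $v$ alone. It preserves their orthogonal complement and has norm at most $\sqrt\eta$ there.

The transition is

$$(v,w)\mapsto\big(\sigma_{a_j}\sigma_{a_i}^{-1}v,\ w+(j-i)(s,\bar as^2)\big).$$

For each character $\chi$ of $\mathbb F_p^2$, the operator preserves the space of functions $f(v)\chi(w)$. For trivial $\chi$ it is $K^2$, since $a_i,a_j$ are independent and $K$ is symmetric. For other $\chi$ it is an average over $a$ of permutation matrices multiplied by $\mathbb E_s\,\chi\big((j-i)(s,\bar as^2)\big)$. By the quadratic Gauss sum bound, this scalar has modulus at most $(\sqrt p+1)/(p-1)\le\sqrt\eta$.

### The tensor

A *configuration* assigns a state to every node so that the two ends of each edge show the same value on it. At each node that carries modes, let one mode record the state, and give any other modes dimension one.

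Let $T$ be the sum, over all configurations, of the corresponding standard basis tensors. Its size is polynomial because the tree is fixed. Set every rank equal to $r=(1-\delta)|B|$.

The indices on one side of an edge determine all states on that side. This follows by induction from the leaves. A node either has its state recorded, or has at least two edges leading away from the given edge, in which case (P2) applies. In particular, $T$ is a $0/1$ tensor. We now normalize it so that $\|T\|=1$.

Fix an edge $j$ and a value $x\in B$. By (P1), a side with $k$ nodes has exactly $|\Sigma|^k$ configurations showing $x$ on that edge. Let $\varphi_x$ and $\psi_x$ be the normalized sums of these configurations on the side of $A_j$ and on the other side. Different values of $x$ give disjoint supports, so both families are orthonormal, and

$$T=|B|^{-1/2}\sum_{x\in B}\varphi_x\otimes\psi_x. \tag{12}$$

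The same count shows that every node state is uniform in a uniformly random configuration.

### Yes case

Let $S$ be a set of size $\delta|V|$ with expansion at most $\eta$. Obtain $X$ by deleting all configurations in which some edge value has its $V$-component in $S$. Across each edge, $X$ is a sum of product tensors indexed by $x\in(V\setminus S)\times\mathbb F_p^2$. Thus $X\in\mathcal M_r$.

In a random configuration, the two $V$-components at each of the $2m$ node–edge incidences form a random edge of the graph. If a configuration is deleted, then either the root has $v\in S$, or some incidence directed away from the root enters $S$ from outside. Hence

$$\mathrm{OPT}_r(T)\le(1+2m\eta)\,\delta. \tag{13}$$

### No case

Let $X\in\mathcal M_r$. For each edge $j$, the span of the $\varphi_x$ in (12) contains a subspace of dimension $\delta|B|$ that is orthogonal to the column space of the $A_j$-unfolding of $X$. Let $\Pi_j$ be the matrix of the orthogonal projection onto this subspace, in the basis $(\varphi_x)$. Put

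$$Z_j=|B|^{-1/2}\sum_{x,x'}\Pi_j(x,x')\,\varphi_x\otimes\psi_{x'} .$$

Then

$$\langle Z_j,X\rangle=0,\qquad\langle Z_j,T\rangle=\|Z_j\|^2=\delta. \tag{14}$$

We claim that

$$|\langle Z_i,Z_j\rangle|\le11\eta^{1/3}\delta\qquad(i\ne j). \tag{15}$$

Removing edges $i$ and $j$ leaves two outer parts and a middle part. The middle part consists of a path of $h\ge1$ nodes joining the two edges, together with side branches.

Consider sequences of states on this path that are consistent along its edges. Call two such sequences *matching* if they agree on every side edge and at every path node that carries a mode. Let $G_{(x,x'),(y,y')}$ be $|\Sigma|^{-h}$ times the number of matching pairs that show $x,x'$ on edge $i$ and $y,y'$ on edge $j$.

Expand $\langle Z_i,Z_j\rangle$. The outer parts and the side branches contribute orthonormal families, as in (12). Only matching pairs remain, and

$$|\langle Z_i,Z_j\rangle|\le\frac1{|B|}\sum_{x,x',y,y'}|\Pi_i(x,x')|\;G_{(x,x'),(y,y')}\;|\Pi_j(y,y')|. \tag{16}$$

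Every path node has a mode or a side edge. By (P2), a matching pair is therefore either identical, or differs on all $h+1$ edges from $i$ to $j$. So $G$ has two blocks.

*The block $x\ne x'$, $y\ne y'$.* Apply (P3) at each successive node. All row and column sums of this block are at most $(2D^{2m}/|\Sigma|)^h\le\eta$, so its operator norm is at most $\eta$. Since $\|\Pi_i\|_F^2=\|\Pi_j\|_F^2=\delta|B|$, it contributes at most $\eta\delta$ to (16).

*The block $x=x'$, $y=y'$.* This block is a product of $h$ operators from (P4). The function $g_i(x)=\Pi_i(x,x)$ takes values in $[0,1]$ and has mean $\delta$, so $\|g_i\|^2\le\delta$. Let $\bar g_i$ be its average over $\mathbb F_p^2$, and define $\bar g_j$ likewise. By (P4) and Lemma 7, the contribution to (16) is at most

$$\langle\bar g_i,K^{2h}\bar g_j\rangle+\sqrt\eta\,\delta\ \le\ \|K\bar g_i\|\,\|K\bar g_j\|+\sqrt\eta\,\delta\ \le\ 10\eta^{1/3}\delta .$$

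This proves (15).

Now let $Z=\sum_jZ_j$. By (14) and (15),

$$\langle Z,T-X\rangle=m\delta,\qquad\|Z\|^2\le m\delta\,(1+11m\eta^{1/3}).$$

Cauchy–Schwarz gives

$$\mathrm{OPT}_r(T)\ge\frac{m\delta}{1+11m\eta^{1/3}}. \tag{17}$$

The ratio of (17) to (13) tends to $m$ as $\eta\to0$. ∎

## 7. What remains open

Theorem 1 and its corollaries are unconditional. The two lower bounds rest on the stated hypotheses.

Theorem 2 concerns the Tucker format with sparse input. It matches Theorem 1 exactly in the limit of small relative error, and within a factor $1+1/R$ otherwise. It does not exclude a better algorithm specific to tensor trains of small rank. We also do not know whether the bound in Theorem 1(c) is optimal for fixed $m\ge2$ and $0<\beta<1$.
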